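\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\op}{\oplus}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\sz}{sz}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
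\newtheorem{defn}[thm]{Definition}
\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Co}[Th]{Corollary}
\numberwithin{equation}{section}

\title{Optimal vanishing ranges for finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $q$ be a power of a prime $p\ge 5$, or let $q=p=3$. We prove a vanishing range of slope $2\frac{q-1}{q+1}$ for the mod $p$ homology of the general linear, symplectic, special unitary and special orthogonal groups over $\F_q$, and show that this slope is optimal in all four families. For the general linear groups we find the exact degree in which the reduced homology begins: it is $2n+1-4\lfloor\frac{n+1}{q+1}\rfloor$ for every $n\ge q$ outside $3q/p$ residue classes modulo $q+1$. Over a prime field, only three residue classes are left out.
\end{abstract}

\maketitle

\section{Introduction}

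Let $q=p^r$ be a prime power. The classical groups over $\F_q$ have no reduced mod $p$ homology in the stable range \cite{Q,FP}. The problem of finding the degree in which this homology begins goes back to Quillen; see \cite{BNP} for its history. Our first result determines the best possible slope of a vanishing range. We write $\UU_N(q)$ for the unitary group of $\F_{q^2}^N$, and $\OO_N(q)$ for the orthogonal group of any non-degenerate quadratic form on $\F_q^N$.

\begin{Th}\label{thm:A}
Suppose that $p\ge5$ or $q=3$, and set $\kappa=\frac{q-1}{q+1}$.

\noindent
(1) The group $\tilde H_d(G;\F_p)$ vanishes in the following cases:
\[\begin{array}{ll}
G=\GL_n(q)\ \text{ or }\ \Sp_{2n}(q), &\quad d<\kappa(2n+2)-1;\\
G=\UU_N(q)\ \text{ or }\ \SU_N(q), &\quad d<\kappa(N+1)-1;\\
G=\OO_N(q)\ \text{ or }\ \SO_N(q), &\quad d<\kappa N-1.
\end{array}\]
(2) If $N$ is a positive multiple of $q+1$, then the groups
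\[\begin{array}{ll}
H_{2\kappa N-1}(\GL_{N-1}(q);\F_p), &\quad H_{\kappa N-1}(\Sp_{N-2}(q);\F_p),\\
H_{\kappa N}(\SU_N(q);\F_p), &\quad H_{\kappa N}(\SO_N(q);\F_p)
\end{array}\]
are all nonzero.
\end{Th}

Measured in the number of hyperbolic planes, the slope in Theorem~\ref{thm:A} is $2\kappa$. Sprehn and Wahl \cite{SW} proved ranges of slope $1$ for the symplectic, unitary and orthogonal groups, extending an unpublished argument of Quillen for $\GL_n$. For $\GL_n(q)$ with $q\ne2$, Galatius, Kupers and Randal-Williams \cite{GKRW} obtained vanishing for $0<d<n+r(p-1)-2$. For $q=2$ they obtained slope $\frac23$, which Wang \cite{Wang} has shown to be optimal; this is again the value of $2\kappa$. Wang's paper leaves open the optimal slope over the other finite fields.

The smallest cases of part (2) are familiar. For $q=3$ and $N=4$, they include the abelianization of $\Sp_2(3)$ and the exceptional $3$-torsion in the Schur multipliers of $\SU_4(3)$ and of $\SO_4^-(3)\cong A_6\times\Z/2$.

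\subsection{The first non-trivial degree}

For the general linear groups we can be more precise.

\begin{Th}\label{thm:B}
Suppose that $p\ge5$ or $q=3$. Let $n+1=f(q+1)+u$, where $f\ge1$ and $0\le u\le q-3q/p$. Then the smallest $d>0$ with $H_d(\GL_n(q);\F_p)\ne0$ is
\[ d=2n+1-4f. \]
\end{Th}

The theorem covers a proportion greater than $1-3/p$ of all ranks. For $2\le n\le p$ the first non-trivial degree is $r(2p-3)$, by work of Friedlander--Parshall \cite{FrP}, Bendel--Nakano--Pillen \cite{BNP} and Sprehn \cite{Sprehn}. Lahtinen and Sprehn \cite{LS} constructed classes of degree $r(2p^m-2p^{m-1}-1)$ for $2\le n\le p^m$. Both formulas contain a factor $r$, which Theorem~\ref{thm:B} shows to be absent in large rank. For example, the reduced homology of $\GL_q(q)$ begins in degree $2q-3$.

Together with Quillen's computation away from $p$, we get the optimal slope of integral homological stability.

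\begin{Co}\label{cor:C}
Suppose that $p\ge5$ or $q=3$. Then $H_d(\GL_n(q),\GL_{n-1}(q);\Z)$ vanishes for $d<\min(2\kappa n,2n-1)$. It is nonzero for $d=2\kappa n$ whenever $q+1$ divides $n$.
\end{Co}

\begin{rem}
Some hypothesis on $q$ is needed in Theorem~\ref{thm:A}, because $H_2(\Sp_2(9);\F_3)\ne0$. For $p=3$ and $q>3$, the proof gives part (1) with $\kappa$ replaced by $\frac34(1-\frac1q)$. We do not treat characteristic $2$. We also make no claim of optimality for the full groups $\UU_N(q)$ and $\OO_N(q)$, or for $\SO_N(q)$ with $N$ odd.
\end{rem}

\subsection{Spectral sequence argument}

As in \cite{SW}, we study a classical group together with its affine subgroups, the pointwise stabilizers of isotropic subspaces. We assemble these subgroups into a complex whose homology is that of an explicit simplicial set of Gram matrices of bounded rank. Only one weight space of the homology of each affine group enters the resulting spectral sequence (Theorem~\ref{thm:SS}). This is precise enough to give both vanishing and non-vanishing.

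The complex is modelled on Quillen's $Q$-construction and on Charney and Lee's description of the Satake compactification \cite{CL}. The functor of forms that appears in its homology is the one which Djament and Vespa \cite{DV} use to compute stable twisted homology.

\subsection{Weights}

The space of Gram matrices is controlled by Dold--Puppe derived functors. If one only counts the $p$-adic digits of a weight, as in \cite{Q}, one obtains the number $r(p-1)$ where the optimal slope requires $q-1$. We close this gap with a restriction on the derived functors of Weyl functors (Theorem~\ref{thm:weights}). It was suggested by the theorem of Jessen--Thorup and Sah on dilations of translational scissors congruence groups; see \cite{Dupont}. Closely related derived functors are studied by Raicu and VandeBogert \cite{RV}.

\medskip

\noindent
{\em Organization of the paper:} Section~\ref{sec:forms} introduces the groups. Section~\ref{sec:weights} proves the restriction on weights, and Section~\ref{sec:gram} applies it to Gram matrices. The spectral sequence is constructed in Section~\ref{sec:SS}. Section~\ref{sec:proofs} proves the main results, except for the statements on $\SU$ and $\SO$, which are proved in Section~\ref{sec:special}. Appendix~\ref{app} computes the homology of a complex of Steinberg modules.

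\section{Forms and affine groups}\label{sec:forms}

In this section we set up a notation that covers the four families at once. Throughout, $p$ is odd, $\kk=\overline{\F}_p$, and chains and homology have coefficients in $\kk$ unless stated otherwise. We put
\[ \gamma=2q/p\ge2. \]
The hypothesis of the main theorems is equivalent to $2\gamma\le q+1$. It is not used before Section~\ref{sec:proofs}.

\subsection{Formed spaces}

A {\em formed space} is a finite-dimensional $\F$-vector space $V$ with a possibly degenerate sesquilinear form $\omega$ such that $\omega(w,v)=\eps\overline{\omega(v,w)}$. Its isometry group is $G(V)$. In the {\em symplectic} and {\em orthogonal} cases, $\F=\F_q$ has the trivial involution, and $\eps=-1$ and $1$ respectively. In the {\em unitary} case, $\F=\F_{q^2}$, $\bar s=s^q$ and $\eps=1$.

In the {\em linear} case, $\F=\F_q$ and all $\F$-vector spaces are graded, $V=V_+\op V_-$. All subspaces and linear maps respect the grading, and a form is an alternating form vanishing on $V_+$ and on $V_-$. A non-degenerate space of dimension $2n$ then has $G(V)=\GL_n(q)$.

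For a vector space $A$, let $A^*$ be its conjugate dual and let $H(A)=A\op A^*$ be the associated hyperbolic space. In the linear case, $(A^*)_\pm=(A_\mp)^*$. Since $p$ is odd, the group of sesquilinear forms on $A^*$ splits as
\[ X(A)\op Z(A), \]
where $X(A)$ consists of the $\eps$-Hermitian forms and $Z(A)$ of the $(-\eps)$-Hermitian forms. In the linear case we only allow forms vanishing on each graded piece, so that both summands are copies of $A_+\otimes A_-$. The functors $X$ and $Z$ are covariant.

For $V$ non-degenerate, let $X_V(A)\subset X(A)$ be the set of forms $x^*\omega$ with $x\in\Hom(A^*,V)$. Define
\[ \nu(V)=\begin{cases}\dim V+2&\text{in the linear and symplectic cases,}\\ \dim V+1&\text{in the unitary case,}\\ \dim V&\text{in the orthogonal case.}\end{cases} \]
The classification of forms over finite fields gives
\begin{equation}\label{eq:small}
X_V(A)=X(A)\quad\text{if }\dim A<\nu(V).
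\end{equation}
In the linear case, $X_V(A)$ consists of the tensors of rank less than $\nu(V)/2$, so equality holds as soon as $A_+$ or $A_-$ has dimension less than $\nu(V)/2$.

For $R\le V$ isotropic, write $V_R=R^\perp/R$. We choose a poset $\cS$ of {\em standard} isotropic subspaces of $V$. In the linear case it consists of the subspaces
\[ \langle e_1,\dots,e_a\rangle\op\langle e^*_{n-b+1},\dots,e_n^*\rangle,\qquad a,b\ge0,\quad a+b\le n, \]
where $(e_i)$ and $(e_i^*)$ are dual bases of $V_+$ and $V_-$. In the other cases it is a maximal chain, starting at $0$. By Witt's theorem, every chain of isotropic subspaces is conjugate under $G(V)$ to a unique chain in $\cS$. The standard subspaces containing $R\in\cS$ give such a poset for $V_R$.

\subsection{Affine groups}

\begin{defn}
For a vector space $A$ and a formed space $W$, let $\cN(A,W)$ be the set $\Hom(A^*,W)\times Z(A)$ with the product
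\[ (x,z)(x',z')=\big(x+x',\ z+z'+\pr_Z\,\omega(x-,x'-)\big). \]
This group is functorial for linear maps of $A$ and form-preserving maps of $W$. For $V$ non-degenerate, put $\Gamma(A,V)=\cN(A,V)\rtimes G(V)$.
\end{defn}

\begin{lem}\label{lem:affine}
(1) The group $\Gamma(A,V)$ is the pointwise stabilizer of $A$ in $G(H(A)\op V)$.

\noindent
(2) Regard $B\op V$ as the subspace $B^\perp$ of $H(B)\op V$. Then
\[ \Gamma(A\op B,V)\cong\cN(A,B\op V)\rtimes\Gamma(B,V), \]
naturally in $A$ and $B$.
\end{lem}

\begin{proof}
The stabilizer in (1) is the semidirect product of $G(V)$ with the group of isometries $g$ that are the identity on $A$ and on $A^\perp/A$. Send such a $g$ to $(x,z)$, where $x(u)$ is the $V$-component of $gu$ for $u\in A^*$, and $z$ is the $Z$-component of the form $-\omega(u,gu')$. The condition that $g$ is an isometry determines its other components from $(x,z)$, and composing two such isometries gives the product above.

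The isometry $(x,z)\in\cN(A,H(B)\op V)$ fixes $B$ pointwise exactly when $x$ has image in $B^\perp$. So both sides of (2) are the pointwise stabilizer of $A\op B$. Under (1), a surjection with kernel $K$ induces passage to $K^\perp/K$, and the inclusion of a summand induces extension by the identity. These descriptions apply to both sides of (2), which gives naturality.
\end{proof}

\subsection{Weight spaces}

Let $A=L_1\op\dots\op L_k$ be a sum of lines, and let $\Phi$ be a functor from $\F$-vector spaces to $\kk$-vector spaces. The monoid $\F^k$ of all diagonal matrices acts on $\Phi(A)$, and its monoid algebra is a product of copies of $\kk$. Hence $\Phi(A)$ is a direct sum of {\em weight spaces}, on which $(s_1,\dots,s_k)$ acts by $\prod s_t^{c_t}$. Here $c_t\ge0$ and $0^0=1$, and a positive exponent is defined modulo $|\F|-1$.

We write $\Phi(A)^\circ$ for the weight space where every $c_t$ is $|\F|-1$. It consists of the elements which are fixed by the diagonal torus and killed by each projection $\pr_t\colon A\to A/L_t$.

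\section{Weights of derived functors}\label{sec:weights}

In this section we restrict the weights of the derived functors of a functor that vanishes on spaces of small dimension.

For an integer $c\ge0$, define its {\em size} $\sz(c)$ to be the minimum of $j+wq/p$ over all expressions
\[ c=jp^l+p^{l_1}+\dots+p^{l_w},\qquad j,w,l,l_1,\dots,l_w\ge0. \]
We will use that
\begin{equation}\label{eq:size}
\begin{gathered}
\sz(c+p^l)\le\sz(c)+\gamma/2,\\
\sz(c)\ge q-1\quad\text{if $c$ is a positive multiple of $q-1$.}
\end{gathered}
\end{equation}
The first statement is clear. For the second, multiply an expression for $c$ by a power of $p$ so that $r$ divides $l$, and reduce each power of $p$ modulo $q-1$ to one of $1,p,\dots,q/p$. The result is a positive multiple of $q-1$ which is at most $j+wq/p$.

For a vector space $U$, let $U[1]$ be its bar construction, the simplicial vector space with $U^m$ in degree $m$. For a partition $\lambda$ with $\ell(\lambda)$ rows, let $\WW_\lambda$ be the Weyl functor over $\kk$ and $\LL_\lambda$ its simple quotient.

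\begin{thm}\label{thm:weights}
If $\pi_d\LL_\lambda(\kk[1])\ne0$, then $d\ge\ell(\lambda)$ and
\[ \sz(|\lambda|)\le\ell(\lambda)+\gamma\,(d-\ell(\lambda)). \]
\end{thm}

We need two facts from \cite[Sec.~II]{ABW}. The skew Weyl functor $\WW_{\lambda/\mu}(U)$ is the image of the natural map from the tensor product of the divided powers of $U$ given by the rows of $\lambda/\mu$ to the tensor product of the exterior powers given by its columns. Moreover, $\WW_\lambda(U\op U')$ has a natural filtration with quotients $\WW_\mu(U)\otimes\WW_{\lambda/\mu}(U')$, for $\mu\subset\lambda$.

If a functor $\Phi$ vanishes in dimensions below $e$, then $\Phi(\kk[1])$ is zero in degrees below $e$. A surjection between two such functors is therefore surjective on $\pi_e$. Note that $\WW_{\lambda/\mu}$ is such a functor if $\lambda/\mu$ has a column of length $e$.

Say that $(\lambda,d)$ {\em occurs} if $\pi_d\WW_\lambda(\kk[1])\ne0$. Its {\em defect} is then $d-\ell(\lambda)\ge0$. By the {\em digits} of an integer we mean the multiset of powers of $p$ in its base $p$ expansion.

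\begin{lem}\label{lem:peel}
Suppose that $(\lambda,d)$ occurs with defect $i$, and let $P$ be a digit of $|\lambda|$. Then some $(\mu,d')$ with $|\mu|=|\lambda|-P$ occurs, such that either its defect is less than $i$, or its defect is $i$ and $\mu$ consists of the first $\ell(\mu)$ rows of $\lambda$.
\end{lem}

\begin{proof}
Let $c=|\lambda|$. Map $\WW_\lambda(U)$ to $\WW_\lambda(U\op U)$ by the diagonal, project to bidegree $(c-P,P)$, and map back by the sum. Since a scalar $s+s'$ acts on $\WW_\lambda(U)$ by $(s+s')^c$, the composite is multiplication by $\binom cP$. This is nonzero modulo $p$. By the filtration above and the Eilenberg--Zilber theorem, there are thus $\mu\subset\lambda$ with $|\mu|=c-P$, and $d'+d''=d$, such that
\[ \pi_{d'}\WW_\mu(\kk[1])\ne0\quad\text{and}\quad\pi_{d''}\WW_{\lambda/\mu}(\kk[1])\ne0. \]
The first column of $\lambda/\mu$ has length $e=\ell(\lambda)-\ell(\mu)$. So $d''\ge e$, and the defect of $(\mu,d')$ is $i-(d''-e)$.

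Let $\lambda^+$ consist of the first $\ell(\mu)$ rows of $\lambda$, and $\lambda^-$ of the other $e$ rows. It remains to show that $d''>e$ if $\mu\ne\lambda^+$. Multiplying exterior powers in each column gives a surjection
\[ \WW_{\lambda^+/\mu}\otimes\WW_{\lambda^-}\longrightarrow\WW_{\lambda/\mu} \]
of functors vanishing in dimensions below $e$. On $\kk[1]$, the first factor of the source has no $\pi_0$, and the second has no homotopy below degree $e$. So $\pi_e$ of the source vanishes, and hence so does $\pi_e$ of the target.
\end{proof}

\begin{lem}\label{lem:digits}
Suppose that $(\lambda,d)$ occurs with defect $i$. Then one can delete at most $2i$ digits of $|\lambda|$ so that the remaining multiset $D$ is empty or satisfies
\[ \textstyle\sum D\le\ell(\lambda)\cdot\min D. \]
\end{lem}

\begin{proof}
We use induction on the number of digits. If there is at most one, delete nothing. Otherwise let $P$ be a largest digit, and $P'$ a smallest one among the others. Apply Lemma~\ref{lem:peel} to $\lambda$ and $P$, obtaining $\mu$. If the defect drops, delete $P$ and apply the induction hypothesis to $\mu$. (The partitions in Lemma~\ref{lem:peel} satisfy $\mu\subset\lambda$, so $\ell(\mu)\le\ell(\lambda)$.) If not, apply the lemma to $\mu$ and $P'$, obtaining $\mu'$. If the defect drops now, delete $P$ and $P'$ and apply the induction hypothesis to $\mu'$.

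In the remaining case, $\mu$ is obtained from $\lambda$, and $\mu'$ from $\mu$, by removing whole rows at the bottom. So the last row of $\mu$ has length at most $P'$, as do all later rows of $\lambda$. Thus
\[ P\le(\ell(\lambda)-\ell(\mu))P'. \]
Let $D'$ be the multiset given by the induction hypothesis for $\mu$. Its elements lie between $P'$ and $P$, so $D=D'\cup\{P\}$ satisfies the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
The first claim holds since $\LL_\lambda$ vanishes in dimensions below $\ell(\lambda)$. The kernel of $\WW_\lambda\to\LL_\lambda$ has composition factors $\LL_\mu$ with $\mu<\lambda$ in the dominance order. By induction along this order, some $(\mu,d')$ occurs with $\mu\le\lambda$ and $d'\le d$. Then $|\mu|=|\lambda|$ and $\ell(\mu)\ge\ell(\lambda)$. Lemma~\ref{lem:digits} writes $|\lambda|$ as $jp^l$, with $j\le\ell(\mu)$, plus at most $2(d'-\ell(\mu))$ powers of $p$. Hence
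\[ \sz(|\lambda|)\le\gamma d'-(\gamma-1)\ell(\mu)\le\gamma d-(\gamma-1)\ell(\lambda).\qedhere \]
\end{proof}

The next result lets us apply the theorem to functors that are not polynomial.

\begin{prop}\label{prop:factors}
Let $\Psi$ be a functor from $\F$-vector spaces to finite-dimensional $\kk$-vector spaces, and let $A=L_1\op\dots\op L_k$. Every weight of $\pi_a\Psi(A[1])$ has exponents $(|\lambda^1|,\dots,|\lambda^k|)$, for partitions $\lambda^t$ and integers $a_t$ such that
\[ \textstyle\sum_t a_t=a,\qquad \pi_{a_t}\LL_{\lambda^t}(\kk[1])\ne0,\qquad \Psi\big(\bigoplus_tL_t^{\op\ell(\lambda^t)}\big)\ne0. \]
In particular, if $\Psi$ vanishes in dimensions below $M$, then $\pi_a\Psi(A[1])=0$ for $a<M$, and a surjection between two such functors is surjective on $\pi_M$.
\end{prop}

\begin{proof}
Consider the functor $\Psi(\bigoplus_t L_t\otimes U_t)$ of $k$ ungraded variables $U_t$. Only spaces of dimension at most $a+1$ matter for $\pi_a$, and on these the functor has a finite composition series. Its factors are external tensor products of simple functors of one variable. These have the form $U\mapsto\LL_\lambda(U\otimes_\F\kk)$, by the classification of simple modules over the monoids of matrices over $\F$ \cite[Sec.~6]{HK}.

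A weight of $\pi_a$ is a weight of $\pi_a$ of some composition factor. The Eilenberg--Zilber theorem now gives the first statement, because a scalar $s$ acts on $\LL_\lambda$ by $s^{|\lambda|}$ and $\LL_\lambda(\kk^{\ell(\lambda)})\ne0$. The second follows since $a_t\ge\ell(\lambda^t)$.
\end{proof}

\section{The space of Gram matrices}\label{sec:gram}

In this section we define the target of the spectral sequence and estimate its homology.

An $m$-simplex of the nerve $B\cN(A,W)$ consists of a map $x=(x_1,\dots,x_m)\colon(A^m)^*\to W$ and an element $z\in Z(A)^m$. Replacing $x$ by its Gram matrix $b=x^*\omega$, with blocks $b_{ij}=\omega(x_i-,x_j-)$, gives an element of
\[ Y(A)_m=X(A^m)\times Z(A)^m. \]
We make $Y(A)$ a simplicial abelian group so that this assignment is simplicial. The operators on $b$ are those of $X(A[1])$. The operators on $z$ are those of $BZ(A)$, except that an inner face $d_i$ replaces $z_i,z_{i+1}$ by $z_i+z_{i+1}+\pr_Zb_{i,i+1}$. The simplicial identities hold because every simplex comes from some $W$.

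For $V$ non-degenerate, let $Y(A,V)\subset Y(A)$ be the image of $B\cN(A,V)$. It consists of the simplices with $b\in X_V(A^m)$. Put
\[ \Psi_V(U)=\kk[X(U)]/\kk[X_V(U)]. \]

\begin{thm}\label{thm:gram}
Let $A=L_1\op\dots\op L_k$ and $\nu=\nu(V)$.

\noindent
(1) We have $\tilde H_d(Y(A,V))=0$ for $d<\nu-1$, and $\tilde H_{\nu-1}(Y(A,V))\cong\pi_\nu\Psi_V(A[1])$ naturally in $A$.

\noindent
(2) If $\tilde H_d(Y(A,V))^\circ\ne0$ and $g=d+1-\nu$, then
\[ (q-1)k\le\nu+\gamma g. \]
In the linear case, also $(q-1)\dim A_\pm\le\nu/2+\gamma g$ for each sign.
\end{thm}

\begin{lem}
The space $Y(A)$ is contractible.
\end{lem}

\begin{proof}
Modulo degenerate simplices, the simplicial abelian group $Y(A)$ is $X(A)\op Z(A)$ in degree $1$, is the group of all blocks $b_{12}$ in degree $2$, and is zero otherwise. The boundary sends $b_{12}$ to $-(2\pr_Xb_{12},\pr_Zb_{12})$, so it is an isomorphism.
\end{proof}

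\begin{proof}[Proof of Theorem~\ref{thm:gram}]
The projection $Y(A)\to X(A[1])$ is a principal fibration with connected structure group $BZ(A)$, and $Y(A,V)$ is the preimage of $X_V(A[1])$. By the lemma, the relative Serre spectral sequence reads
\begin{equation}\label{eq:serre}
\pi_a\Psi_V(A[1])\otimes H_e(Z(A))\ \Longrightarrow\ \tilde H_{a+e-1}(Y(A,V)).
\end{equation}
It is natural in $A$. Part (1) follows from (\ref{eq:small}) and Proposition~\ref{prop:factors}.

For (2), choose $a+e=d+1$ such that the $\circ$-part of the left hand side is nonzero. The weights of $Z(A)\otimes_{\F_p}\kk$ are products of two terms $s_t^{p^l}$, and $H_*(Z(A))$ is the tensor product of the exterior algebra on this space in degree $1$ and the divided power algebra on it in degree $2$. So in a weight of $H_e(Z(A))$, the exponent of $s_t$ is a sum of $h_t$ powers of $p$, with $\sum h_t\le2e$.

Take $\lambda^t$ and $a_t$ as in Proposition~\ref{prop:factors}, and put $m_t=\ell(\lambda^t)$. The total exponent of $s_t$ is a positive multiple of $q-1$. By (\ref{eq:size}) and Theorem~\ref{thm:weights},
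\[ q-1\le\gamma a_t-(\gamma-1)m_t+\gamma h_t/2. \]
We have $\sum m_t\ge\nu$ by (\ref{eq:small}). Summing over $t$ gives
\[ (q-1)k\le\gamma(a+e)-(\gamma-1)\nu=\nu+\gamma g. \]
In the linear case, the $m_t$ belonging to each sign add up to at least $\nu/2$. The $a_t$ belonging to each sign therefore add up to at most $a-\nu/2$. Summing over one sign gives the last inequality.
\end{proof}

\section{The spectral sequence}\label{sec:SS}

In this section we relate the affine groups to the spaces $Y(A,V)$. Fix $A$ and a non-degenerate $V$. For each $R\in\cS$, choose a splitting $V=H(R)\op V_R$ and a decomposition $R=L_1\op\dots\op L_j$, listing the lines of $R_+$ first in the linear case.

Let $\St(R)$ be the Steinberg module, with its apartment class $[L_1,\dots,L_j]$; see Appendix~\ref{app}. For $\xi\in H_d\Gamma(A\op R,V_R)$, write
\[ \langle\xi\rangle=[L_1,\dots,L_j]\otimes\xi\ \in\ \big(\St(R)\otimes H_d\Gamma(A\op R,V_R)\big)_{\GL(R)}. \]
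Let $K_d(R)$ consist of the $\langle\xi\rangle$ with $\xi$ in the $\circ$-part with respect to the lines of $R$. For $j\le1$, it is isomorphic to this $\circ$-part.

\begin{thm}\label{thm:SS}
There is a first quadrant spectral sequence, natural in $A$,
\[ E^1_{j,d}=\bigoplus_{R\in\cS,\ \dim R=j}K_d(R)\ \Longrightarrow\ H_{j+d}(Y(A,V)). \]
Its first differential is $d^1\langle\xi\rangle=\pm\sum_t(-1)^t\langle\rho_t\xi\rangle$. Here $\rho_t$ is induced by the inclusion of pointwise stabilizers that forgets $L_t$, followed by conjugation by an element of $G(V)$ taking the remaining lines to the chosen lines of a standard subspace.
\end{thm}

For a nonempty chain $J=(R_0<\dots<R_l)$ in $\cS$, let $P_J\le G(V_{R_0})$ be the stabilizer of the subspaces $R_i/R_0$, and put $W_J=R_l^\perp/R_0$. A subchain $J'$ gives compatible maps $P_J\to P_{J'}$ and $W_J\to W_{J'}$. Define $\Theta$ to be the total complex of
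\[ \bigoplus_J C_*\big(P_J;C_*(B\cN(A,W_J))\big), \]
where $J$ is placed in degree $l$, and the differential in this direction is the alternating sum of the deletions of the $R_i$. Taking Gram matrices on the summands with $l=0$ defines a chain map $\Theta\to C_*(Y(A,V))$.

\begin{prop}\label{prop:abutment}
The map $\Theta\to C_*(Y(A,V))$ is a quasi-isomorphism.
\end{prop}

For a formed space $W$, let $T(W)$ be the complex with basis the chains $0<R_1<\dots<R_l$ of isotropic subspaces, in degree $l\ge0$. It is the augmented chain complex of the poset of nonzero isotropic subspaces, shifted by one.

\begin{lem}\label{lem:webb}
(1) If $W$ is degenerate, then $T(W)$ is acyclic.

\noindent
(2) If $W$ is non-degenerate, then $T(W)$ is the direct sum of a split acyclic complex and a complex of projective $\kk[G(W)]$-modules. In particular, $C_*(G(W);T(W))\to T(W)_{G(W)}$ is a quasi-isomorphism.
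\end{lem}

\begin{proof}
In (1), the poset is contracted by $R\le R+\rad W\ge\rad W$. For (2), a theorem of Webb \cite[Sec.~2.7]{Webb} gives such a decomposition whenever every nontrivial $p$-subgroup $Q$ has a contractible fixed poset. The subspace $(W^Q)^\perp$ is a nonzero $Q$-module, so $I=W^Q\cap(W^Q)^\perp$ is nonzero. The fixed poset is then contracted by $R\ge R^Q\le R^Q+I\ge I$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:abutment}]
It suffices to treat one simplicial degree $m$ of the nerves $B\cN(A,W_J)$, and there the map splits over the simplices $(b,z)$ of $Y(A,V)$. Fix one, and let $U$ be $(A^m)^*$ with the form $b$. Write $\Map(U,W)$ for the set of form-preserving linear maps, injective or not. We must show that the total complex
\[ \Theta_b=\bigoplus_JC_*\big(P_J;\kk[\Map(U,W_J)]\big) \]
is a resolution of $\kk$.

Let $\cS_b$ be the set of $R\in\cS$ with $\Map(U,V_R)\ne\emptyset$. It is closed downwards and has minimum $0$, so it is contractible. The set $\Map(U,W_J)$ is nonempty exactly when $J$ lies in $\cS_b$. Augmentation therefore gives a map from $\Theta_b$ to the simplicial chain complex of $\cS_b$, and it is enough to show that this is a quasi-isomorphism. Filter both complexes by the bottom term $R_0$ of $J$. Replacing $V$ by $V_{R_0}$, we need only consider the graded piece with $R_0=0$. By Shapiro's lemma, that of $\Theta_b$ is quasi-isomorphic to
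\[ C_*\Big(G(V);\bigoplus_{x\in\Map(U,V)}T\big(x(U)^\perp\big)\Big). \]

If $x(U)$ is degenerate, so is $x(U)^\perp$, and the summand is acyclic. The remaining $x$ are the embeddings of $U/\rad U$ in $V$. By Witt's theorem they form one orbit, with stabilizer $G(V')$ for $V'=x(U)^\perp$. By Lemma~\ref{lem:webb}, the graded piece is thus quasi-isomorphic to $T(V')_{G(V')}$.

By Witt cancellation, $R\in\cS$ lies in $\cS_b$ exactly when $V'$ has an isotropic subspace of the same (graded) dimension as $R$. So the orbits of chains in $T(V')$ correspond to the chains in $\cS_b$ starting at $0$. This identifies $T(V')_{G(V')}$ with the graded piece of the target.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SS}]
Filter $\Theta$ by the dimension of the top term of $J$. The associated graded is a sum over $R\in\cS$. Let $J$ have top term $R$, and put $B=R/R_0$. Lemma~\ref{lem:affine} gives
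\[ \cN(A,W_J)\rtimes P_J\ \cong\ \Gamma(A\op B,V_R)\rtimes\bar P_J, \]
where $\bar P_J\le\GL(B)$ is the stabilizer of the subspaces $R_i/R_0$. This is compatible with the deletion of any term other than $R$. So the summand for $R$ is computed by a spectral sequence starting from the homology of the complexes
\begin{equation}\label{eq:piece}
\bigoplus_{J\text{ with top }R}C_*\big(\bar P_J;\Phi_d(R/R_0)\big),\qquad\Phi_d(B)=H_d\Gamma(A\op B,V_R).
\end{equation}

Filter (\ref{eq:piece}) by $R_0$. By Shapiro's lemma, the Solomon--Tits theorem and the projectivity of $\St(B)$, the piece for $R_0$ has homology $(\St(B)\otimes\Phi_d(B))_{\GL(B)}$, concentrated in degree $\dim B$. The remaining differential deletes the bottom term of a flag. We obtain the complex of Proposition~\ref{prop:steinberg}, whose homology is $K_d(R)$, concentrated in degree $j=\dim R$. Hence the summand for $R$ has homology $K_d(R)$ in degree $j+d$. This identifies the $E^1$-term, and Proposition~\ref{prop:abutment} identifies the abutment.

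To compute $d^1$, map $\Theta$ to its quotient formed by the chains with $R_0=0$. By Shapiro's lemma, this quotient computes the homology of $G(V)$ with coefficients in $\bigoplus C_*(B\cN(A,R_l^\perp))$, the sum being over all isotropic chains $0<R_1<\dots<R_l$. Its $E^1$-term is the sum of the groups $(\St(R)\otimes\Phi_d(R))_{\GL(R)}$, and the map on $E^1$-terms is the inclusion of the $K_d(R)$. In the quotient, $d^1$ deletes the top term of a flag. This takes $[L_1,\dots,L_j]$ to the alternating sum of the apartment classes with one line omitted, which is the stated formula.
\end{proof}

\section{Vanishing and non-vanishing}\label{sec:proofs}

In this section we prove the main results for the groups $G(E)$, with $E$ non-degenerate. From now on we assume that $2\gamma\le q+1$.

A {\em frame} $\alpha$ is a set of independent lines in $E$ whose sum $A$ is isotropic. Writing $E=H(A)\op V$, put
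\[ h_d(\alpha)=\tilde H_d(\Gamma(A,V))^\circ,\qquad y_d(\alpha)=\tilde H_d(Y(A,V))^\circ. \]
Thus $h_d(\emptyset)=\tilde H_d(G(E))$ and $\nu(E)=\nu(V)+2|\alpha|$. As a subspace of the homology of the pointwise stabilizer of $A$, the group $h_d(\alpha)$ does not depend on the splitting. An inclusion $\alpha\subset\alpha'$ induces a map $\rho\colon h_d(\alpha')\to h_d(\alpha)$. An isometry $g$ induces an isomorphism $h_d(\alpha)\to h_d(g\alpha)$, which is the identity if $g$ preserves each line of $\alpha$.

Call a linear form on $y_d(\alpha)$ {\em symmetric} if it is invariant under the permutation matrices in $\GL(A)$.

\begin{prop}\label{prop:criterion}
Suppose that $y_i(\alpha)=0$ for all frames $\alpha$ and all $i<d$.

\noindent
(1) Then $h_i(\alpha)=0$ for all $\alpha$ and all $i<d$.

\noindent
(2) Suppose also that $y_d(\beta)$ has a nonzero symmetric linear form for some frame $\beta$, and that $y_d(\alpha)=y_{d+1}(\alpha)=0$ whenever $|\alpha|<|\beta|$. Then $h_d(\emptyset)\ne0$.
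\end{prop}

\begin{proof}
Take the $\circ$-part of the spectral sequence of Theorem~\ref{thm:SS} with respect to $\alpha$, discarding the class of a point if $\alpha$ is empty. It converges to $y_*(\alpha)$. Its column $0$ is $h_*(\alpha)$, and column $j$ is a quotient of a sum of groups $h_*(\alpha')$ with $|\alpha'|=|\alpha|+j$. Part (1) follows by downward induction on $|\alpha|$.

The rows below $d$ therefore vanish. So for each $\alpha$ we have a complex
\begin{equation}\label{eq:row}
\bigoplus_{\alpha''}h_d(\alpha'')\xrightarrow{\pm(\rho_1-\rho_2)}\bigoplus_{\alpha'}h_d(\alpha')\xrightarrow{\ \rho\ }h_d(\alpha)\longrightarrow y_d(\alpha)\longrightarrow0,
\end{equation}
where $\alpha'$ and $\alpha''$ are obtained by adding the lines of a standard subspace of dimension one or two. It is exact at $h_d(\alpha)$ and $y_d(\alpha)$. Its homology at the second term is a quotient of $y_{d+1}(\alpha)$.

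We construct a $G(E)$-invariant family of linear forms $\phi_\alpha$ on the groups $h_d(\alpha)$, such that $\phi_\alpha\circ\rho=\phi_{\alpha'}$ whenever $\alpha\subset\alpha'$. Let $\phi_\beta$ be the pullback of the given form on $y_d(\beta)$. It is nonzero and vanishes on the images of the maps $\rho$. Since it is symmetric, it can be transported unambiguously to all conjugates of $\beta$. Put $\phi_\alpha=0$ for all other frames with $|\alpha|\ge|\beta|$.

Now let $|\alpha|<|\beta|$, and assume that the family is defined on larger frames. The sum of the $\phi_{\alpha'}$ vanishes on the image of the first map in (\ref{eq:row}), since both $\rho_1$ and $\rho_2$ pull it back to $\phi_{\alpha''}$. By hypothesis, $h_d(\alpha)$ is the cokernel of that map. So there is a unique $\phi_\alpha$ with $\phi_\alpha\circ\rho=\phi_{\alpha'}$ for the frames $\alpha'$ in (\ref{eq:row}). Every extension of $\alpha$ by one line is conjugate to one of these under $\Gamma(A,V)$, so the identity holds for all extensions. Invariance follows from uniqueness.

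Finally, $\phi_\emptyset$ pulls back to $\phi_\beta\ne0$. Hence $h_d(\emptyset)\ne0$.
\end{proof}

\subsection{Vanishing ranges}

\begin{proof}[Proof of Theorem~\ref{thm:A}(1) for the groups $G(E)$]
Suppose that $y_d(\alpha)\ne0$, with $|\alpha|=k$. By Theorem~\ref{thm:gram}, the number $g=d+1-\nu(V)$ is nonnegative and
\begin{align*}
(q-1)\nu(E)&=(q-1)\nu(V)+2(q-1)k\\
&\le(q+1)\nu(V)+2\gamma g\ \le\ (q+1)(d+1).
\end{align*}
Thus $d\ge\kappa\nu(E)-1$, and Proposition~\ref{prop:criterion}(1) applies.
\end{proof}

For Theorem~\ref{thm:B} we need a slightly better bound.

\begin{lem}\label{lem:GLbound}
Let $G(E)=\GL_n(q)$, with $n$, $f$ and $u$ as in Theorem~\ref{thm:B}. Then $y_d(\alpha)=0$ for all $\alpha$ and all $d\le2n-4f$.
\end{lem}

\begin{proof}
Suppose otherwise, and keep the notation of the previous proof. As $\nu(V)=2n+2-2k$, we have $0\le g\le2k-4f-1$. So $k\ge2f+1$.

If $k\ge2f+2$, then Theorem~\ref{thm:gram}(2) and $2\gamma\le q+1$ give
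\[ 2n+2\ \ge\ k(q+1)-\gamma(2k-4f-1)\ \ge\ (2f+2)(q+1)-3\gamma. \]
This says that $u\ge q+1-3q/p$. If $k=2f+1$, then $g\le1$ and one of $A_\pm$ has dimension at least $f+1$. The last inequality of Theorem~\ref{thm:gram} gives
\[ n+1\ \ge\ (f+1)(q-1)-\gamma+2f+1, \]
that is, $u\ge q-2q/p$. Both cases contradict the hypothesis on $u$.
\end{proof}

\subsection{Symmetric linear forms}

We use the d\'ecalage isomorphism of Quillen and Illusie \cite[I.4.3.2.1]{Illusie}, which identifies $\pi_M\Lambda^M(B[1])$ naturally with the divided power $D^M(B)$. Suppose that $B$ has a basis $b_1,\dots,b_f$ and that $M=f(q-1)$. Taking the coefficient of
\begin{equation}\label{eq:monomial}
b_1^{[q-1]}\cdots b_f^{[q-1]}
\end{equation}
is then a linear form on $D^M(B)\otimes\kk$ that is invariant under the symmetric group $\Sigma_f$. For $\F=\F_q$ it is nonzero on the $\circ$-part.

For an ungraded $\F_q$-vector space $U$, let $I_M(U)$ be the quotient of $\kk[U^M]$ by the span of the linearly dependent tuples. It is a free $\kk[\GL_M(q)]$-module. Put $\Pt_M(B)=\pi_MI_M(B[1])$. For $\dim B=1$, this is the analogue of the group of polytopes modulo translations.

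\begin{lem}\label{lem:polytope}
If $f\ge1$ and $M\ge f(q-1)$, then $\big(\Pt_M(\F_q^f)^\circ\big)_{\Sigma_f}\ne0$.
\end{lem}

\begin{proof}
The exterior product is a surjection $I_M\to\Lambda^M\otimes\kk$ of functors vanishing in dimensions below $M$. By Proposition~\ref{prop:factors}, $\Pt_M(B)$ surjects onto $D^M(B)\otimes\kk$. So (\ref{eq:monomial}) settles the case $M=f(q-1)$.

For larger $M$, consider the concatenation map $I_{M-1}\otimes I_1\to I_M$. It is surjective. Its kernel is a direct sum of copies of $I_{M-1}$, one for each way of writing the last vector as a nonzero linear combination of the others. The source has no $\pi_{M-1}$ on $B[1]$. So the connecting homomorphism, followed by the projection to one copy, is a natural surjection $\Pt_M(B)\to\Pt_{M-1}(B)$. The lemma follows by induction.
\end{proof}

\subsection{Proofs of the main results}

In both of the following proofs we apply Proposition~\ref{prop:criterion}(2) to a frame $\beta$, with $E=H(A)\op V$, in degree $d=\nu(V)-1$. For a smaller frame, $\nu(V)$ is larger by at least $2$. So the required vanishing of $y_d$ and $y_{d+1}$ follows from Theorem~\ref{thm:gram}(1), which also gives $y_d(\beta)=\big(\pi_{\nu(V)}\Psi_V(A[1])\big)^\circ$.

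\begin{proof}[Proof of Theorem~\ref{thm:B}]
Vanishing follows from Lemma~\ref{lem:GLbound} and Proposition~\ref{prop:criterion}(1). For non-vanishing, let $\beta$ have $f$ lines of each sign. Then $\nu(V)=2M$ for $M=n+1-2f=f(q-1)+u$, and $d=2n+1-4f$.

The tensors of rank exactly $M$ span a subfunctor of $\Psi_V$. The quotient vanishes in dimensions below $2M+2$, so the inclusion is an isomorphism on $\pi_{2M}$. A tensor of rank $M$ is a sum $\sum v_i\otimes v_i'$ formed from two independent $M$-tuples. These are unique up to the action of $\GL_M(q)$, which acts on the second tuple by the inverse transpose. The subfunctor is therefore $(I_M(U_+)\otimes I_M(U_-))_{\GL_M(q)}$. The complexes $I_M(A_\pm[1])$ consist of free modules and have no homology below degree $M$, so the K\"unneth spectral sequence gives
\[ y_d(\beta)\cong\big(\Pt_M(A_+)^\circ\otimes\Pt_M(A_-)^\circ\big)_{\GL_M(q)}. \]

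By Lemma~\ref{lem:polytope}, the finite-dimensional $\GL_M(q)$-module $(\Pt_M(\F_q^f)^\circ)_{\Sigma_f}$ has a simple quotient $S$. Every matrix is conjugate to its transpose, so the twist of $S$ by the inverse transpose has the same Brauer character as the dual of $S$. These two simple modules are thus isomorphic. Projecting both factors to $S$ and pairing them gives a nonzero symmetric linear form on $y_d(\beta)$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(2) for $\GL$ and $\Sp$]
Let $N=f(q+1)$. The statement for $\GL$ is the case $u=0$ of Theorem~\ref{thm:B}. Let $E$ be symplectic of dimension $N-2$, and let $\beta$ have $f$ lines. Then $M=\nu(V)$ equals $f(q-1)$, and $d=\kappa\nu(E)-1$. We showed above that all $y_i(\alpha)$ vanish for $i<d$.

The Pfaffian map $b\mapsto b^{[M/2]}$, from $X(U)=\Lambda^2U$ to $\Lambda^MU$, vanishes on forms of rank less than $M$ and hits every decomposable element. It induces a surjection $\Psi_V\to\Lambda^M\otimes\kk$, which is surjective on $\pi_M$. So (\ref{eq:monomial}) gives the required linear form.
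\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Since $2\kappa\ge1$, Theorem~\ref{thm:A}(1) shows that the relative homology with $\F_p$-coefficients vanishes for $d<2\kappa n$. For a prime $\ell\ne p$, Quillen's computation \cite{Q} shows that $H_d(\GL_{n-1}(q);\F_\ell)\to H_d(\GL_n(q);\F_\ell)$ is an isomorphism for $d\le2n-2$. The integral groups are finitely generated, so the first claim follows.

If $q+1$ divides $n$, then in degree $2\kappa n-1$ the mod $p$ homology of $\GL_{n-1}(q)$ is nonzero and that of $\GL_n(q)$ is zero. So the relative mod $p$ homology is nonzero in degree $2\kappa n$. The lower integral groups vanish, as $2\kappa n\le2n-4$, and the second claim follows from the universal coefficient theorem.
\end{proof}

\section{Special unitary and orthogonal groups}\label{sec:special}

In this section $E$ is unitary or orthogonal, of dimension $N>0$. The determinant takes values in a cyclic group of order prime to $p$. The homology of its kernel is therefore the sum of the groups $H_*(G(E);\chi)$, over the powers $\chi$ of the determinant. So the following result completes the proof of Theorem~\ref{thm:A}.

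\begin{thm}
If $\chi\ne1$, then $H_d(G(E);\chi)=0$ for $d<\kappa N$. If $q+1$ divides $N$, then $H_{\kappa N}(G(E);\det^{-1})\ne0$.
\end{thm}

\begin{proof}
An element $g\in\GL(B)$ acts on $H(B)$ with determinant $\det g/\overline{\det g}$. So $\chi$ is trivial on $\GL(B)$ in the orthogonal case. In the unitary case it is nontrivial on $\GL(B)$ for $B\ne0$, but trivial on matrices with entries in $\F_q$.

Redefine $\Phi(A)^\circ$ as the weight space with positive exponents on which the diagonal torus acts by $\chi^{-1}$. Its exponents are still positive multiples of $q-1$. Let $\Theta^\chi$ be defined like $\Theta$, with the coefficients tensored by $\chi$. In the unitary case, keep only the chains with $R_0=0$ and omit the deletion of $R_0$.

\smallskip
\noindent
{\em The $E^1$-term.} Filtering by the top term gives the $E^1$-term and differential of Theorem~\ref{thm:SS}, with coefficients $\chi$. In the orthogonal case the proof is unchanged. In the unitary case the summand for $R$ is
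\[ \big(\St(R)\otimes\chi\otimes H_d(\Gamma(A\op R,V_R);\chi)\big)_{\GL(R)}. \]
It consists of the $\langle\xi\rangle$ with $\xi$ in the $\circ$-part, since no other weight restricts to $\chi^{-1}$ on the torus.

\smallskip
\noindent
{\em The abutment.} Let $C^\chi(A,V)$ be the complex of $G(V)$-coinvariants of
\[ C_*\Big(B\cN(A,V),\ \bigcup_{W<V}B\cN(A,W)\Big)\otimes\chi. \]
Projection to the summand $J=(0)$ is a chain map $\Theta^\chi\to C^\chi(A,V)$, and we claim that it is a quasi-isomorphism. Fix $(b,z)$ and $U$ as in the proof of Proposition~\ref{prop:abutment}. If $b$ has rank $\dim V$, then only $J=(0)$ contributes, and $\Map(U,V)$ is a free orbit of surjections. So the claim holds over $(b,z)$.

If $b$ has smaller rank, we must show that $\Theta_b^\chi$ is acyclic. By Lemma~\ref{lem:webb}, its graded pieces are quasi-isomorphic to the complexes $(T(V')\otimes\chi)_{G(V')}$. An orbit of chains contributes only if $\chi$ is trivial on its stabilizer. In the unitary case this never happens, as $V'\ne0$. In the orthogonal case it happens exactly when the top term of the chain is Lagrangian in $V'$. So we may assume that there is an isometry $U/\rad U\cong V_R$ for some nonzero $R\in\cS$, which is then the maximum of $\cS_b$. Fix one. For $J$ with top term $R$, each $x\in\Map(U,W_J)$ induces an automorphism of $V_R$. Taking its determinant maps $\Theta^\chi_b$ to the relative chain complex of $(\cS_b,\cS_b\setminus\{R\})$, by a quasi-isomorphism on each graded piece. Both posets have minimum $0$, so this complex is acyclic. This proves the claim.

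\smallskip
\noindent
{\em Conclusion.} Let $\Psi^\chi(U)$ be the $G(V)$-coinvariants of $\kk[\Hom(U^*,V)]\otimes\chi$, modulo the non-surjective maps. It vanishes in dimensions below $\dim V$. The subgroup $Z(A)$ is central in $\Gamma(A,V)$, and $G(V)$ acts freely on surjections. So the relative Serre spectral sequence now reads
\[ \pi_a\Psi^\chi(A[1])\otimes H_e(Z(A))\ \Longrightarrow\ H_{a+e}(C^\chi(A,V)). \]
Using it in place of (\ref{eq:serre}) proves Theorem~\ref{thm:gram} for $H_d(C^\chi(A,V))$, with $d$ and $\dim V$ in place of $d+1$ and $\nu(V)$.

Put $h_d(\alpha)=H_d(\Gamma(A,V);\chi)^\circ$ and $y_d(\alpha)=H_d(C^\chi(A,V))^\circ$. An isometry acts on the first of these through conjugation and through $\chi$. By the new definition of the $\circ$-part, it acts trivially if it preserves each line of $\alpha$. Also $\chi$ is trivial on permutation matrices. So Proposition~\ref{prop:criterion} holds with the same proof. The inequality in the proof of Theorem~\ref{thm:A}(1) becomes $(q-1)N\le(q+1)d$, which gives the vanishing statement.

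Finally, let $N=f(q+1)$ and $\chi=\det^{-1}$. The Witt index of $E$ is at least $f$, so there is a frame $\beta$ with $f$ lines. Then $M=\dim V=f(q-1)=\kappa N$. Smaller frames have $y_M=y_{M+1}=0$, since their spaces $V$ have dimension at least $M+2$. Sending $x\colon U^*\to V$ to $\Lambda^Mx$ defines a surjection $\Psi^\chi(U)\to\Lambda^M(\bar U)\otimes\kk$, where $\bar U$ is the conjugate space. So $H_M(C^\chi(A,V))$ surjects onto $D^M(\bar A)\otimes\kk$. A nonzero scalar $s_t$ acts on the monomial (\ref{eq:monomial}) by $\bar s_t^{\,q-1}=s_t/\bar s_t$, so this monomial lies in the $\circ$-part. Proposition~\ref{prop:criterion}(2) now gives $H_M(G(E);\chi)\ne0$.
\end{proof}

\appendix

\section{A complex of Steinberg modules}\label{app}

In this appendix we compute the homology of the complex used in Section~\ref{sec:SS}. The result is an algebraic form of Mitchell and Priddy's splitting of Steinberg summands \cite{MP}.

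We recall some standard facts; see \cite{Hum}. The flags $0=B_0<\dots<B_l=B$ span a complex whose differential deletes interior terms. By the Solomon--Tits theorem, its homology $\St(B)$ is concentrated in degree $j=\dim B$. It is a projective $\kk[\GL(B)]$-module, generated by any one apartment class
\[ [L_1,\dots,L_j]=\sum_{w\in\Sigma_j}\operatorname{sgn}(w)\,\big(0<L_{w(1)}<L_{w(1)}\op L_{w(2)}<\dots<B\big). \]
Shuffling flags gives a product $\St(B)\otimes\St(B')\to\St(B\op B')$, which concatenates apartment classes. For graded $B$ and graded flags, the Eilenberg--Zilber theorem gives $\St(B)=\St(B_+)\otimes\St(B_-)$, so the same facts hold.

For a functor $\Phi$, put $\cM(B)=(\St(B)\otimes\Phi(B))_{\GL(B)}$. It depends only on the (graded) dimension of $B$, and each of its elements has the form $\langle\xi\rangle=[L_1,\dots,L_j]\otimes\xi$. Deleting the bottom term of a flag and passing to $B/B_1$ induces the differential
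\[ \partial\langle\xi\rangle=\sum_t(-1)^{t-1}\langle\pr_t\xi\rangle. \]

\begin{prop}\label{prop:steinberg}
Let $R$ be a sum of $j$ lines. Consider the complex $(\bigoplus_B\cM(B),\partial)$, where $B$ runs over one quotient of $R$ of each (graded) dimension and $\cM(B)$ has degree $\dim B$. Its homology is concentrated in degree $j$, where it is $\{\langle\xi\rangle\mid\xi\in\Phi(R)^\circ\}$.
\end{prop}

\begin{proof}
First take the ungraded case. Write $\cM_i=\cM(\F^i)$, and let $K_i\subset\cM_i$ be the image of $\Phi(\F^i)^\circ$. The product with $\St(\F)$ and the inclusion $\F^{i-1}\subset\F\op\F^{i-1}$ give a map $\iota\colon\cM_{i-1}\to\cM_i$.

Let $\xi\in\Phi(\F^i)$ be a weight vector with $\langle\xi\rangle\ne0$. The torus fixes the apartment class, so each exponent of $\xi$ is $0$ or $|\F|-1$. If two exponents were $0$, the transposition of the corresponding lines would fix $\xi$ and negate the apartment class. Since $p$ is odd, this would force $\langle\xi\rangle=0$. So at most one exponent is $0$, and after a permutation it is the first. Therefore
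\[ \cM_i=K_i+\iota K_{i-1}. \]
The formula for $\partial$ shows that $\partial K_i=0$, and that $\partial\iota$ is the identity on $K_{i-1}$. So $\partial\colon\cM_i\to\cM_{i-1}$ has kernel $K_i$ and image $K_{i-1}$, which proves the result.

In the graded case we have a double complex, obtained by applying the ungraded construction to each variable of $\Phi(B_+\op B_-)$. Each $\cM_i$ is an exact functor of $\Phi$, by projectivity. The result follows by taking homology in one variable and then in the other.
\end{proof}

\end{document}
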